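\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\II}{I\!I}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}

\begin{document}
\title[Isometric immersions in Cartan's dimension]
{Isometric Immersions with Integrable Second Fundamental Form in Cartan's Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A negatively curved $n$-manifold has no $C^2$ isometric immersion into $\R^{2n-2}$, even locally, and a closed one has none into $\R^{2n-1}$. We show that, for immersions with integrable second fundamental form, the first obstruction persists while the second can disappear. For every $n\ge3$, hyperbolic $n$-space and all closed hyperbolic $n$-manifolds have $C^1$ isometric immersions into $\R^{2n-1}$ whose second fundamental form is locally in $L^p$ for some $p>1$ and satisfies the Gauss equations almost everywhere. The dimension is optimal. Likewise, every closed three-manifold with nowhere vanishing curvature tensor has such an embedding into $\R^5$, although a generic metric has no smooth local immersion there.
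\end{abstract}
\maketitle

\section{Introduction}

Negative curvature restricts isometric immersions in two ways. The first is local and algebraic: by Cartan \cite{Car} and Otsuki \cite{Ot}, the Gauss equations of a negatively curved $n$-manifold have no solution in codimension less than $n-1$. Pieces of hyperbolic space $\mathbb H^n$ attain this bound, so we call $2n-1$ \emph{Cartan's dimension}. The second is global. No closed negatively curved manifold has a $C^2$ isometric immersion into $\R^{2n-1}$ \cite{CK,Ot}, and for $n=2$ the theorems of Hilbert and Efimov exclude all complete surfaces with curvature at most $-1$. Whether $\mathbb H^n$ immerses smoothly into $\R^{2n-1}$ for $n\ge3$ is a long-standing problem (cf. \cite{Mo,DOV}). Smooth immersions into $\R^{2n}$ were obtained recently in \cite{H2n}. In the class $C^1$ both restrictions vanish \cite{Na,Ku}, but then there is no second fundamental form.

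Chen--Slemrod--Wang \cite{CSW} proposed to look for global immersions in between, with second fundamental form in $L^\infty$ or $L^p$. They constructed $C^{1,1}$ immersions into $\R^3$ for special metrics of negative curvature. In this paper we prove a global existence theorem of this kind in Cartan's dimension, for all $n\ge3$. Our main theorem, Theorem \ref{main}, and its consequences give, for some $p>1$:

\smallskip
(i) isometric immersions of class $C^1\cap W^{2,p}_{loc}$ of $\mathbb H^n$, and of every closed hyperbolic $n$-manifold, into $\R^{2n-1}$, while none of class $W^{2,1}_{loc}$ exists in lower dimension;

(ii) isometric embeddings of class $C^1\cap W^{2,p}$ into $\R^5$ of every closed three-manifold whose curvature tensor vanishes nowhere.
\smallskip

\noindent Thus the higher-dimensional Hilbert theorem fails in a class that still detects Cartan's bound. The metrics in (ii) are generic, and generic metrics need $\R^6$ for smooth immersions, even locally \cite{GR}. Our exponent $p$ is close to $1$. We do not reach the range $p>2$ of the compensated compactness framework in \cite{CSW}, we make no claim about the Codazzi and Ricci equations, and the smooth problem for $\mathbb H^n$ remains open.

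In Section 2, we derive the Gauss equations in $W^{2,1}$ and formulate our algebraic hypothesis. In Section 3, we introduce small-slope variables and a weight that measures the cost of removing a metric defect. In Section 4, we remove the defect in a flat model by piecewise affine maps with finitely many local patterns. In Section 5, we show that a rounded fold can be made exactly isometric on most of its volume. In Section 6, we combine these steps so that the total weight decreases, and iterate.

Several ingredients come from earlier work. Approximation by folded maps is due to Burago--Zalgaller \cite{BZ}, our folds are built with Brehm's extension procedure \cite{Br}, and folds were rounded in Conti--Maggi \cite{CM}. The corrugation formula is of the type used in Lewicka--Pakzad \cite{LP}. Defects that vanish on a closed set are treated in Cao--Sz\'ekelyhidi \cite{CS}, and the use of a normal direction with definite second fundamental form on a hypersurface goes back to Hungerb\"uhler--Wasem \cite{HW}. For related Sobolev counterexamples and Gauss equations on surfaces, see \cite{LM,FM,NN}.

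\section{The Isometric Immersion Problem in Cartan's Dimension}

Let $(M,g)$ be a smooth Riemannian $n$-manifold with curvature tensor $R$. If $u\in W^{2,1}_{loc}(M;\R^N)$ and $du\cdot du=g$ a.e., then the Hessian $\II=\nabla^2u$ is normal to $u$ a.e. For a vector-valued symmetric form $B$, let $\gamma(B)$ be the curvature tensor with
$$
\gamma(B)(X,Y,X,Y)=B(X,X)\cdot B(Y,Y)-|B(X,Y)|^2 .
$$

\begin{proposition}\label{gauss}
For such $u$, we have $\gamma(\II)=R$ a.e. In particular, $N\ge2n-1$ if $g$ has negative sectional curvature.
\end{proposition}

\begin{proof}
First let $n=2$. At almost every point, say $0$, the map $du\in W^{1,1}$ is differentiable in the $L^2$ sense \cite[\S6.1]{EG}. So there is a quadratic polynomial $P$ such that $|d(u-P)|^2$ has mean $o(s^2)$ on $B_s$, and $g$ and $dP\cdot dP$ have the same $1$-jet at $0$. Then
$$
g-dP\cdot dP=2\operatorname{sym}\nabla\big(du(0)^T(u-P)\big)+o(s^2)\quad\text{in the mean on }B_s .
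$$
The operator $h\mapsto\partial_{22}h_{11}-2\partial_{12}h_{12}+\partial_{11}h_{22}$ annihilates symmetric gradients. Testing at scale $s$ shows that it annihilates $g-dP\cdot dP$ at $0$. Hence these two metrics have the same curvature at $0$, and the Gauss equation for $P$ gives the claim.

For $n\ge3$, apply this to almost every plane parallel to a given one in a chart, and subtract the Gauss equation of that plane in $M$. Finitely many plane directions determine a curvature tensor. The last assertion is Otsuki's lemma \cite{Ot}: if all sectional curvatures of $\gamma(B)$ are negative, then the values of $B$ span a space of dimension at least $n-1$.
\end{proof}

From now on, $M$ is closed, $n\ge3$, and $N=2n-1$. We write $\xi^2=\xi\otimes\xi$. Our hypothesis says that the Gauss equations have solutions close to large product forms.

\medskip
\noindent{\bf Framework (G).} For every $x\in M$ and unit covector $\xi$ at $x$, there are orthonormal covectors $\xi_1=\xi,\xi_2,\dots,\xi_{n-1}$ with the following property. For every $h>0$, there is a smooth family of $\R^{n-1}$-valued symmetric forms $B(y,\e)$, defined near $(x,0)$, such that
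$$
\gamma(B(y,\e))=\e R(y),\qquad B(x,0)=(\xi_1^2,h\xi_2^2,\dots,h\xi_{n-1}^2).
$$

\begin{example}\label{ex1}
Metrics of constant curvature $c$ satisfy (G). Take a local orthonormal coframe $\xi_1,\dots,\xi_n$ and $B=\sum\xi_i^2\eta_i$ with $\eta_i\in\R^{n-1}$. The equations are $\eta_i\cdot\eta_j=\e c$ for $i<j$. They are submersive at $(E_1,hE_2,\dots,hE_{n-1},0)$, as one sees by varying $\eta_j$ in the span of $\eta_1,\dots,\eta_{j-1}$.
\end{example}

\begin{example}\label{ex2}
If $n=3$ and $R$ vanishes nowhere, then (G) holds. Identify $R$ with a symmetric form $\mathcal R$ on covectors. The equations become $\operatorname{cof}B_1+\operatorname{cof}B_2=\e\mathcal R$. Choose a unit $\xi_2\perp\xi_1$ with $\mathcal R(\xi_1,\xi_2)=0$ and $(\mathcal R\xi_1,\mathcal R\xi_2)\ne0$; this is possible whether or not $\mathcal R\xi_1=0$. Substitute $B_1=\xi_1^2+\e\beta_1$ and $B_2=h\xi_2^2+\e\beta_2$, and divide by $\e$. At $\e=0$, in a basis $\xi_1,\xi_2,\xi_3$, the forms $\beta_1,\beta_2$ produce all entries except the $(1,2)$ entry. The remaining equation is $\mathcal R(\xi_1,\xi_2)=0$, which is submersive in $(\xi_1,\xi_2)$. The implicit function theorem applies.
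\end{example}

\section{Small-Slope Formulation}

The \emph{defect} of a map $u$ is $D=g-du\cdot du$, and $\rho=|D|^{1/2}$, with the operator norm. The \emph{eccentricity} of a positive form is the ratio of its extreme eigenvalues. Constants $C$, $c$, and those in $\lesssim$, depend only on $n$ unless stated otherwise.

\subsection{The flat model}
Given $a\in M$, a length $s$, and a slope $\theta\ge s$, write
\begin{equation}\label{rep}
u(\exp_a(sx))=u_*+s\,O\big(x+\theta^2z(x),\,\theta v(x)\big),
\end{equation}
with $O$ orthogonal, $z\in\R^n$, and $v\in\R^{n-1}$. For $f=(v,z)$,
\begin{equation}\label{def}
D=\theta^2\big(\D(f)+G-\theta^2\nabla z^T\nabla z\big),\qquad \D(f)=-\nabla v^T\nabla v-\nabla z-\nabla z^T,
\end{equation}
where $G=\theta^{-2}(g-I)$ is $O(s^2/\theta^2)$ in every $C^j$. We say that $u$ is \emph{bounded at scale} $(s,\theta)$ if near each point there is such a representation with $f$ bounded in every $C^j$. These bounds pass between overlapping charts, since normal charts differ by Euclidean motions up to $O(s^2)$.

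The operator $\D$ is concave in $\nabla f$. It is invariant under translations and under the shears
$$
(v,z)\mapsto\big(v+Lx,\ z-L^Tv-\tfrac12L^TLx+\Theta x\big),\qquad\Theta^T=-\Theta .
$$
The scaling $(x,v,z)\mapsto(\ell x,\theta\ell v,\theta^2\ell z)$ multiplies it by $\theta^2$. A composition of these transformations is called a \emph{normalization}.

\begin{lemma}\label{nash}
Let a domain be covered, with bounded overlap, by the halves of balls, each of which is the unit ball in some normalization. Suppose that the normalizations of intersecting balls are boundedly related, that $f$, $\chi\in[0,1]$, and a symmetric field $T$ are bounded in every $C^j$ in these normalizations, and that $T\ge tI$ and $\D(f)-T\ge tI$, with $t$ small. Then there is a smooth $f'$, equal to $f$ outside $\supp\chi$, with
$$
|\D(f')-(1-\chi^2)\D(f)-\chi^2T|\le t^2,\quad\|f'-f\|_{C^1}\le C,\quad\|f'\|_{C^j}\le C_jt^{-m_j}.
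$$
The constants depend on the assumed bounds, and the exponents only on $n$.
\end{lemma}

\begin{proof}
On balls of radius $t^2$, the field $\D(f)-T$ is relatively close to a constant positive matrix. By Nash's decomposition and a partition of unity, $\chi^2(\D(f)-T)$ is a sum of terms $a^2\xi^2$. Here $\xi$ is constant and bounded, $a$ is bounded and supported in one ball, and the derivatives of $a$ are bounded by powers of $1/t$. The terms fall into a bounded number of groups, with disjoint supports in each group. For one term and a unit vector $E$, replace $(v,z)$ by
$$
v+\frac{\sqrt2a}{\lambda}\sin(\lambda\xi\cdot x)E,\qquad z-\frac{\sqrt2a}{\lambda}\sin(\lambda\xi\cdot x)\nabla(v\cdot E)-\frac{a^2}{4\lambda}\sin(2\lambda\xi\cdot x)\xi .
$$
This lowers $\D$ by $a^2\xi^2+O(1/\lambda)$ and changes $f$ by a bounded amount in $C^1$. Treat the groups in turn, taking for $\lambda$ successively higher powers of $1/t$.
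\end{proof}

\subsection{Admissible maps and their weight}
Fix large constants $\Gamma$ and $A_0$. A $C^1$ map $u$ with $D\ge0$ is \emph{admissible} if, on $U=\{D\neq0\}$, it is $C^2$ and $D$ has eccentricity at most $\Gamma$. For $x\in U$, let $r(x)$ be the supremum of the radii $r$ such that $B(x,r)\subset U$ and
$$
r|\nabla^2u|\le\rho,\qquad r|\nabla D|\le\rho^2,\qquad rA_0\le\rho\qquad\text{on }B(x,r).
$$
Then $r$ is $1$-Lipschitz, and $\rho$ is comparable to $\rho(x)$ on $B(x,r(x))$. The \emph{weight} is $A=\rho/r$. Since $|\nabla\rho|\le|\nabla D|/2\rho$, for any $a\ge A_0$,
\begin{equation}\label{wt}
|\nabla^2u|\le a,\ \ |\nabla D|\le a\rho\ \text{ on }U\cap B(x,\rho(x)/a)\quad\Longrightarrow\quad A(x)\le2a .
\end{equation}

\begin{lemma}\label{prep}
Let $c_0>0$ be small in terms of $\Gamma$. Let $u$ be admissible, with $\sup\rho$ and $1/A_0$ small in terms of $\Gamma,c_0$. Then there are a smooth function $\theta$ on $U$ with $c_0\rho/2\le\theta\le2c_0\rho$, and a smooth map $u_1$ on $U$, bounded at scale $(r/2,\rho)$, such that
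$$
|D_1-\theta^2g|\le\theta^2/10,\qquad|u_1-u|\le C\rho r,\qquad|du_1-du|\le C\rho .
$$
The bounds depend on $\Gamma$ and $c_0$.
\end{lemma}

\begin{proof}
The tangential part of $\nabla^2u$ is $O(|\nabla D|)$. Hence $u$ has representations \eqref{rep} at scale $(r/2,\rho)$ that are bounded in $C^2$. Average the first-order Taylor polynomials of $u$ with a partition of unity at scale $\e r$. The result is bounded in every $C^j$, and its defect differs from $D$ by $O(\e\rho^2)$. Let $\theta$ be a smoothing of $c_0\rho$ at scale $r$. Now follow the proof of Lemma \ref{nash} with $\chi=1$ and target defect $\theta^2g$, performing each step in its own chart. The last two terms of \eqref{def} add negligible errors.
\end{proof}

The next lemma cuts $U$ into pieces that fit into single charts.

\begin{lemma}\label{cut}
Let $\mu$ be a finite measure on $U$ and $\tau>0$. There is a smooth $\zeta:U\to[0,1]$, with $r|\nabla\zeta|\le\tau$ and $r^j|\nabla^j\zeta|\le C_j$, such that:

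{\rm(i)} $J=\{x:\zeta\not\equiv1\text{ on }B(x,r(x)/2)\}$ satisfies $\mu(J)\le\tau\mu(U)$;

{\rm(ii)} each component of $\bigcup_{x\in\supp\zeta}B(x,r(x)/2)$ is covered by at most $C(\tau,M)$ balls $B(y,r(y)/2)$.
\end{lemma}

\begin{proof}
Let $L$ be a large integer. One of the $L$ sets $\{\log r\in[jL,(j+1)L)+L^2\mathbb Z\}$ has measure at most $\mu(U)/L$. Let $\zeta_1$ be a function of $\log r$, with slope $O(1/L)$, equal to $0$ on the middle thirds of these intervals and to $1$ outside their middle two-thirds. The midpoints divide $U$ into bands $e^{-L^2}r_*\le r\le r_*$.

For each band, take a maximal $L^2r_*$-separated set in $M$. About each of its points, choose a sphere of radius in $[L^2r_*,2L^2r_*]$ whose $Lr_*$-neighborhood has the least measure in the band. Since $M$ is doubling, these neighborhoods together carry a fraction $O(1/L)$ of the measure of the band. Let $\zeta_2$ be a function of the distance to the spheres, rising from $0$ at $Lr_*/4$ to $1$ at $Lr_*/2$. Smooth $\zeta_1\zeta_2$ at scale $r/100$. Each component in (ii) lies in one band and inside one sphere.
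\end{proof}

\section{Piecewise Affine Solutions of the Flat Model}

Let $F$ be smooth near a compact set $E\subset\R^n$. Let a neighborhood of $E$ be tiled by dyadic cubes $Q$ of sides $\ell_Q$, each carrying a power $\theta_Q$ of $2$. Distances near $Q$ are measured in units of $\ell_Q$. We assume the following for every $Q$ within distance $\bar R$ of $E$. On the ball of radius $\bar R$ about $Q$, the numbers $\ell$ and $\theta$ differ from $\ell_Q$ and $\theta_Q$ by factors of at most $2$, and in a normalization with scaling $(\ell_Q,\theta_Q)$,
\begin{equation}\label{reg}
I/8\le\D(F)\le8I,\qquad|\nabla^2F|\le\eta .
\end{equation}

\begin{proposition}\label{fold}
There are $\bar R,\eta,R_0,C_0$, and a finite list of patterns, depending only on $n$, with the following property. There is a continuous piecewise affine $f$ with $\D(f)=0$, defined within distance $2R_0$ of $E$. For each $Q$ meeting $E$, in a suitable normalization, on the ball of radius $R_0$ about $Q$, we have $|f-F|+|\nabla f|+|\nabla F|\le C_0$, the cubes and the cells and values of $f$ form a pattern from the list, and $f$ is not affine.
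\end{proposition}

On the space of points $X=(x,v,z)$, put $q(X)=|v|^2+2x\cdot z$. Call a set \emph{short} if $q(X-X')\le0$ for all pairs of its points, and \emph{null} if equality always holds. Normalizations preserve these notions, and an affine $f$ has a null graph exactly when $\D(f)=0$. In the coordinates $y=(x-z)/\sqrt2$ and $Y=((x+z)/\sqrt2,v)$, we have $q=|Y|^2-|y|^2$. By Kirszbraun's theorem, the maximal short sets are the graphs of $1$-Lipschitz maps $Y=\varphi(y)$ on $\R^n$. Call such a set \emph{complete} if it is a locally finite union of null convex $n$-dimensional cells, that is, if $\varphi$ is a piecewise isometry. ``Over'' refers to the projection to $x$. We use five facts.

\smallskip
(a) \emph{Insertion} \cite{Br}. Let $\PP$ be complete and $a\notin\PP$, and suppose that $\{X\in\PP:q(X-a)>0\}$ is bounded. Remove this set and add the segments from $a$ to its boundary. The result is complete. Indeed, $\Omega=\{y:|\varphi(y)-Y_a|>|y-y_a|\}$ is star-shaped about $y_a$ by the triangle inequality. For $y\in\partial\Omega$, map $[y_a,y]$ isometrically onto $[Y_a,\varphi(y)]$. This is consistent along each ray, by the equality case of the triangle inequality. Since $q(\cdot-a)$ is affine on each cell, $\partial\Omega$ is polyhedral, and the new map is an isometry on the cone over each facet.

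(b) Every finite short set lies in a complete set \cite{Br}: start from a bounded piecewise isometry and insert the points in turn. A complete set contains the convex hull of each of its null subsets.

(c) The $x$-projection of a complete set contains the interior of its convex hull. This is Minty's theorem \cite{Mi} on the range of a maximal monotone map, applied to the continuous monotone map $y\mapsto x$. The fibers are convex, by maximality.

(d) If $x_1$ lies strictly between $x_0$ and $x_2$, and $q(X_0-X_1)\le0$ and $q(X_1-X_2)\le0$, then $q(X_0-X_2)\le0$. Indeed, $q(X)/|x|$ is subadditive on vectors whose $x$-components have the same direction.

(e) If two complete sets share a point over every $x$ in an open set, then they coincide over it. By (d), a point of the first set over $x$ is short with respect to all points of the second in other fibers. Within one fiber, $v$ is constant, so the same holds there. Now use maximality.

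\begin{proof}[Proof of Proposition \ref{fold}]
All radii below depend only on $n$. We choose $\bar R$ larger than all of them and then $\eta$ small, so that $F$ is as close to an affine map as needed on every ball that occurs.

\smallskip
{\it Step 1. Finite data.} Normalize each $Q$ with translations in the lattices $\ell_Q\mathbb Z^n$, $\theta_Q\ell_Q\mathbb Z^{n-1}$, $\theta_Q^2\ell_Q\mathbb Z^n$, and with $L$ and $\Theta$ integral in the rescaled variables, so that $F$ and $\nabla F$ are bounded at $Q$. The transitions between nearby cubes have bounded dyadic coefficients with bounded denominators. Hence there are finitely many of them.

Round the value of $F$ at the center of $Q$ to a fixed fine dyadic lattice, and call the resulting point a \emph{sample}. By \eqref{reg}, nearby samples form a short set. We shall treat the cubes in finitely many groups, each consisting of well-separated cubes. We make each choice a fixed function of the normalized configuration near the cube. By induction, only finitely many configurations occur at each step.

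\smallskip
{\it Step 2. A null polyhedron.} If $X$ is short with respect to the samples surrounding $x$, then $X$ lies within a bounded distance of the graph of $F$. This is because $q$ is quadratic in $v$, while the vectors from $x$ to these samples positively span $\R^n$ and so control $z$. Moreover, for points $X,X'$ with $|(v,z)-F(x)|\le H$ and $|(v',z')-F(x')|\le H$, where $H\ge1$, \eqref{reg} gives
\begin{equation}\label{far}
q(X-X')\le CH^2-c|x-x'|^2 .
\end{equation}
So there is $R_1$ beyond which shortness is automatic for the points considered in this step.

When $Q$ is treated, collect the samples, and the vertices of the polyhedra $\PP_{Q'}$ already constructed, for all cubes within distance $3R_1$. This set is short by induction. By (b), it lies in a complete set $\hat\PP_Q$, which contains these $\PP_{Q'}$. Let $\PP_Q$ be the part of $\hat\PP_Q$ over the closed cube $Q$. It is compact, and its fibers are nonempty by (c). The induction continues by \eqref{far}.

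The union $\PP$ of the $\PP_Q$ locally coincides with a complete set. Indeed, near $x$ it is contained in $\hat\PP_Q$, where $Q$ is the last treated cube containing $x$. For a nearby $x'$ with last cube $Q'$, fact (e) shows that $\hat\PP_Q$ and $\hat\PP_{Q'}$ have the same fiber over $x'$, and this fiber lies in $\PP$. By (d), (b), and (e), $\PP$ then coincides with a complete set over each ball that we use.

\smallskip
{\it Step 3. Removal of vertical cells.} The plane $\Pi$ of a cell may contain \emph{vertical} directions $(0,0,\omega)$. Let $d$ be the dimension of the space of these directions. We lower the largest positive value of $d$ by one.

For each $Q$, insert a point $a$ near the sample of $Q$ raised by a large constant $H$ in the first component of $v$. Then $q(X-a)>0$ for all points $X$ of the original $\PP$ over $Q$, so no original cell survives. Insertions only add segments, and $F$ is nearly affine, so all points stay within $CH$ of the graph of $F$. By \eqref{far} and (d), each insertion acts over a ball of radius $O(H)$, independently of the number of groups. Thus the groups can be chosen so that these balls are disjoint within each group.

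Choose $a$ generically, so that $(x_a,v_a)$ lies in the $(x,v)$-projection of no nearby plane $\Pi$, and $x_a$ lies in the $x$-projection of no such plane with $d>0$. A new plane is spanned by $a$ and $\Pi\cap\{q(\cdot-a)=0\}$. By the first condition, its vertical directions are those vertical directions of $\Pi$ along which $q(\cdot-a)$ is constant, namely those with $(x-x_a)\cdot\omega=0$. Since $\Pi$ is null, its $x$-projection has dimension $n-d$ and is orthogonal to the vertical directions. By the second condition, $d$ drops by one if it was positive.

After $n$ such rounds, every cell is a graph over $x$. The fibers are finite and convex, so $\PP$ is the graph of a continuous piecewise affine $f$ with $\D(f)=0$. The finiteness of the patterns bounds $\nabla f$. Finally, by \eqref{far}, $f$ cannot be affine on a sufficiently large ball.
\end{proof}

\section{Exact Isometry on Most of a Cube}

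Given orthonormal covectors $\xi_1,\dots,\xi_{n-1}$, choose an orthonormal basis $\nu_1,\dots,\nu_n$, each with component $n^{-1/2}$ along a fixed unit covector orthogonal to all $\xi_\alpha$. Put
$$
H=\sum_\alpha\xi_\alpha^2,\qquad S_i=H+\nu_i^2,\qquad S=\sum_iS_i=nH+I .
$$
Each $S_i$ is positive definite. A \emph{$\nu$-cube} is a cube in normal coordinates at its center with $dx_i=\nu_i$.

\begin{proposition}\label{finish}
Assume {\rm(G)}. For each $b\in(0,1)$ there is $\sigma=\sigma(n,b)>0$ with the following property. For each $h\in(0,1]$ there is $\e>0$, and each unit covector $\xi$ can be completed to an orthonormal family $\xi_1=\xi,\dots,\xi_{n-1}$, such that the following holds. Let $u$ be smooth on a $\nu$-cube $Q$ of side $\ell$. Suppose that
$$
\Big|\nabla^2u-\kappa\Big(\xi_1^2\mathbf n_1+h\sum_{\alpha\ge2}\xi_\alpha^2\mathbf n_\alpha\Big)\Big|\le\e\kappa,\qquad|D-\delta S|+\ell|\nabla D|\le\e\delta,
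$$
where $\kappa\ge1/\e$, $\kappa\ell\le\e$, $\delta=\sigma^{10}(h\kappa\ell)^2$, and the $\mathbf n_\alpha$ are orthonormal normals at the center. Then $u$ can be changed inside $Q$, by $O(\kappa\ell)$ in $du$, to a $C^2$ map with
$$
D\ge0,\qquad\rho\le h\kappa\ell,\qquad|\nabla^2u|\lesssim\kappa,\qquad|\nabla D|\lesssim\kappa\rho .
$$
Its defect vanishes on a set of measure at least $(1-b)|Q|$, and has eccentricity at most $C$ elsewhere.
\end{proposition}

\begin{proof}
We work near one pair $(x,\xi)$, with the family $B$ given by (G). Our hypotheses tolerate small errors in the frame, so compactness then gives a uniform $\e$. Rescale so that $\kappa=1$. Then $B(y)=B(y,\kappa^{-2})$, with the original value of $\kappa$, solves the Gauss equations of the rescaled metric. Constants in $O_h$ may depend on $h$ and on this family. Put
$$
h_1=1,\quad h_\alpha=h\ \ (\alpha\ge2),\qquad H_y=\sum h_\alpha^{-1}B_\alpha(y),\qquad S_y=nH_y+g .
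$$
For small $\e$, the form $H_y$ is close to $H$.

\smallskip
{\it Step 1. Local models.} In normal coordinates at $y$, consider, up to a rigid motion,
$$
P_y(x)=\Big(x-\tfrac16\sum_\alpha B_\alpha(x,x)B_\alpha x,\ \tfrac12B(x,x)\Big),\qquad B=B(y).
$$
Its metric is $I-\frac13\gamma(B)(\cdot,x,\cdot,x)+O(|x|^4)$. So, on a cube of side $l$ and for $\delta\le l^2$, the map $P_y^\delta(x)=P_y(x-\frac12\delta S_yx)$ has defect $\delta S_y+O_h(l^3)$, with gradient $O_h(l^2)$.

Suppose that on this cube, for some $e\in[l,1]$ and some normal frame,
\begin{equation}\label{near}
|\nabla^2u-B(y)|\le e,\qquad|D-\delta S_y|+l|\nabla D|\le el^2 .
\end{equation}
Place $P_y^\delta$ so that $Z=P_y^\delta-u$ has $Z(0)=0$ and $dZ(0)=O_h(el^2)$, with matching normal frames. Then $\nabla^2Z=O_h(e)$ and $dZ=O_h(el)$. Comparing the Christoffel symbols of the two induced metrics gives $du^T\nabla^2Z=O_h(el)$. By integration, $du^TdZ=O_h(el^2)$ and $du^TZ=O_h(el^3)$. Cut off $Z$ in a boundary layer of width $\sigma l$. This replaces $u$ by $P_y^\delta$ on a concentric cube, and changes $D$, $\nabla D$, and $\nabla^2u$ by
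\begin{equation}\label{glue}
O_h(el^2\sigma^{-2}),\qquad O_h(el\sigma^{-3}),\qquad O_h(e\sigma^{-2}),
\end{equation}
respectively. For small $\e$, we may therefore assume that $u=P_y^\delta$ on a slightly smaller $Q$, with $\delta$ comparable to $\sigma^{10}h^2\ell^2$.

\smallskip
{\it Step 2. Concentration of the defect.} Take $1/\sigma$ to be an integer, and divide $Q$ into cubes of side $\ell'=\sigma\ell$. Put $\delta'=(\sigma/2)^{10}h^2\ell'^2$. Choose a smooth $1$-periodic function $s$ of mean $1$, with $|s^{(j)}|\lesssim\sigma^{-1-j}$, such that $s\ge\delta'/\delta$, with equality outside the $2\sigma$-neighborhood of $\mathbb Z$, and $s\ge c/\sigma$ on the $\sigma$-neighborhood. With the origin at a corner of $Q$, put
$$
s_i=s(x_i/\ell'),\qquad T_i=\delta\int_0^{x_i}\big(s(x'/\ell')-1\big)\,dx' .
$$
Let $m$ be a large constant. We use a cutoff $\chi$ that rises from $0$ to $1$ across $O(m)$ layers of small cubes along $\partial Q$. It rises to $1/2$ with gradient $O(1/m\ell')$. It then rises to $1$ in steps of height $1/2m$, taken within distance $\sigma\ell'$ of the faces of the small cubes.

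Extend the normals to a smooth normal frame of $u$, and put $\mathbf n=\sum h_\alpha^{-1}\mathbf n_\alpha$, so that $\II\cdot\mathbf n=H_y+O_h(\ell)$. Define
$$
V=\frac\chi2\sum_i\big(T_i'\,\mathbf n-T_i\,\partial_iu\big).
$$
Then $|dV|\lesssim\sigma^7h\ell$ and $|\nabla^2V|\lesssim\sigma^5h$. Since $du^T\mathbf n=0$, the defect of $u+V$ is
\begin{equation}\label{conc}
\delta\Big((1-\chi)S_y+\chi\sum_is_i\,(H_y+\nu_i^2)\Big)+O(|\nabla\chi|\delta\ell')+O(\sigma^{14}h^2\ell^2)+O_h(\ell^3).
\end{equation}
The main term has bounded eccentricity and lies between $c\delta'$ and $C\delta/\sigma$. The first error is $O(1/m)$ relative to it, on both parts of the cutoff. The other errors are much smaller than $\delta'$, provided that $\sigma$ is small and $\ell/\sigma^{20}$ is small in terms of $h$ and $B$. Differentiating the same expansion gives $|\nabla D|\lesssim\sigma^7h^2\ell$, which is less than $\sqrt{\delta'}$.

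Consider the parts of the small cubes where $\chi=1$ and all $s_i=\delta'/\delta$. There $T_i$ is affine, so $V=O_h(\delta)$ with all derivatives. These parts contain $\nu$-cubes, with parallel transported frames, on which \eqref{near} holds with $\delta'$ in place of $\delta$ and $e=O_h(\ell/\sigma^2)$. Apply Step 1 on each of them; the errors \eqref{glue} are again negligible. We obtain cubes that fill a fraction $1-C\sigma$ of $Q$ and satisfy the hypothesis of Step 2 with $\sigma/2$ in place of $\sigma$.

\smallskip
{\it Step 3. The limit.} If $\sigma\le2^{-20}$, the ratio $\ell/\sigma^{20}$ does not increase from one generation to the next, so the construction continues indefinitely. The changes of the Hessian are summable, so the maps converge in $C^2$. The defect of the limit vanishes on the intersection of the generations, which has measure at least $(1-C\sigma)|Q|$. Near any other point the sequence is eventually constant, and the estimates of Step 2 hold.
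\end{proof}

A rounded fold bends in one normal direction only. The next lemma uses the other $n-2\ge1$ directions to produce the hypotheses of Proposition \ref{finish}.

\begin{lemma}\label{seed}
Let $b,\kappa_0\in(0,1)$, and let $\sigma=\sigma(n,b)$. There are $\ell_*,h_0>0$ with the following property. For any orthonormal $\xi_\alpha$, any $\kappa\in[\kappa_0,1/\kappa_0]$, and any constant matrix $C^{-1}I\le D_0\le CI$, there is a smooth $f^*=(v^*,z^*)$, supported in the open unit cube, with $v^*\in\R^{n-2}$, such that:

{\rm(i)} $D^*=D_0+\D(f^*)$ is positive, and its norm and eccentricity are bounded independently of $b$ and $\kappa_0$;

{\rm(ii)} on disjoint $\nu$-cubes of side $\ell_*$ and total volume at least $1-b$,
$$
\nabla^2v^*=h_0\kappa\,(\xi_2^2,\dots,\xi_{n-1}^2),\qquad D^*=\delta_*S,\quad\text{where }\delta_*=\sigma^{10}(h_0\kappa\ell_*)^2 .
$$
The $C^j$ norms of $f^*$ and $(D^*)^{-1}$ are bounded in terms of $b$ and $\kappa_0$.
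\end{lemma}

\begin{proof}
Pack most of the unit cube with finitely many disjoint $D_0$-ellipsoids, and most of these with equal $\nu$-cubes. This fixes $\ell_*$. In one ellipsoid, centered at $0$, the map with
$$
v_\alpha=\tfrac12h_0\kappa(\xi_\alpha\cdot x)^2\quad(\alpha\ge2),\qquad z=-\tfrac16h_0^2\kappa^2\sum_{\alpha\ge2}(\xi_\alpha\cdot x)^3\xi_\alpha
$$
has $\D=0$. Cut it off in a thin outer shell, with $h_0$ so small that $|\D|$ is much smaller than $D_0$ there.

Let $\Psi$ be a regularized maximum of $\frac12x\cdot D_0x$ and $\frac12\delta_*x\cdot Sx+\text{const}$. Choose the constant so that the transition occurs in a second shell, between the first shell and the $\nu$-cubes. Adding $\frac12(D_0x-\nabla\Psi)$ to $z$ replaces $D_0$ by $\nabla^2\Psi\ge\delta_*S$. Finally, apply Lemma \ref{nash} to $(v,z-\frac12D_0x)$, with $T=\delta_*S/2$ and with $\chi=1$ on the second shell and supported near it. Up to a small error, the defect is then a convex combination of forms of bounded eccentricity. All choices are uniform in the data.
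\end{proof}

\section{Existence of Isometric Immersions: Main Theorem and Examples}

\subsection{Reduction of the weight}

\begin{proposition}\label{stage}
Assume {\rm(G)}. There are $p>1$ and positive constants $\Gamma,\rho_0,A_*,C_*,c_*$, depending on $(M,g)$, with the following property. Let $A_0\ge A_*$, and let $u$ be admissible with $\rho\le\rho_0$ and $\int_UA^p<\infty$. Then there is an admissible $u'$, equal to $u$ outside $U$ and $C^2$ on $U$, such that
\begin{gather}
\rho'\le\rho/2,\quad|u'-u|\le C_*\rho r,\quad|du'-du|\le C_*\rho,\quad|\nabla^2u'|\le C_*A\quad\text{on }U,\label{s1}\\
\int_{U'}A'^p\le\frac12\int_UA^p+C_*A_0^p|U|,\qquad|U'|\le(1-c_*)|U| .\label{s2}
\end{gather}
\end{proposition}

\begin{proof}
We choose the parameters in the order
$$
\Gamma,\ c_0,\ \eta_0;\qquad b,\ \kappa_0,\ K;\qquad t,\ p,\ \tau;\qquad\rho_0,\ A_* .
$$
The first three depend only on $n$. With $m=m(n)\ge1$ from Step 3, put $r_0=t^{2m+1}$ and $w=t^2r_0$.

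\smallskip
{\it Step 1. Folding.} Take $u_1$ and $\theta$ from Lemma \ref{prep}. Apply Lemma \ref{cut} to the sum of the two probability measures on $U$ proportional to $A^p\,dx$ and to $dx$. On each component in Lemma \ref{cut}(ii), the functions $\rho$ and $r$ vary by factors bounded in terms of $\tau$. So $u_1$ has a single representation \eqref{rep} there, by a map $F$ with bounds depending on $\tau$. Since $\rho_0$ and $1/A_*$ are chosen last, the last two terms of \eqref{def} are negligible in $C^1$ throughout. We therefore work with $\D$ until Step 5.

Tile the component by maximal dyadic cubes of side at most $\eta_0r$, and let $\theta_Q$ be the power of $2$ nearest to $\theta$ at the center. For small $\eta_0$, Proposition \ref{fold} applies with $E=\supp\zeta$ and gives $f$. From now on, estimates are stated in the normalization of a nearby cube. In the original variables, the unit of slope is comparable to $\theta$, and the unit of curvature is comparable to $A$.

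\smallskip
{\it Step 2. Rounding.} A \emph{fold} is a common facet of two cells across which $\nabla f$ jumps. Near an interior point of a fold, after a shear, $f=(\alpha|s|,-\frac12|\alpha|^2s\xi)$, where $s=\xi\cdot x$ is the signed distance to the fold and $\alpha\ne0$. Fix a smooth even function $V$ with $V(s)=|s|$ for $|s|\ge1$, $\int_0^1V'^2=1$, and $V''\ne0$ a.e. in $(-1,1)$. The map
$$
\Big(\alpha wV(s/w),\ -\tfrac12|\alpha|^2w\,\xi\int_0^{s/w}V'^2\Big)
$$
has $\D=0$ and equals $f$ for $|s|\ge w$. Use this rounding on each fold, at distance more than $r_0$ from its boundary. Elsewhere use mollifications of $f$ at scale $w$. Join these maps by partitions of unity at scales at least $cr_0$, and call the result $f_w$.

By concavity, $\D(f_w)\ge-Cw/r_0=-Ct^2$, and $|\nabla^jf_w|\lesssim w^{1-j}$. Outside a set $\mathcal N$, the map $f_w$ is locally affine or an exactly rounded fold. The set $\mathcal N$ lies within $Cw$ of the folds and within $Cr_0$ of their boundaries. Since there are finitely many patterns, its $Cw$-neighborhood has measure $O(wr_0)$ in each cube.

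\smallskip
{\it Step 3. A positive defect.} Let $\zeta'=(1-t)\zeta$ and $F'=(1-\zeta')F+\zeta'f_w$, with $\tau\le t^2$. If $\bar v$ is the $v$-component of $f_w-F$, then
$$
\D(F')=(1-\zeta')\D(F)+\zeta'\D(f_w)+\zeta'(1-\zeta')\nabla\bar v^T\nabla\bar v+O(\tau).
$$
Thus $\D(F')\ge c(1-\zeta')I$ everywhere, and $\D(F')\le C(1-\zeta')I$ outside $\mathcal N$. Apply Lemma \ref{nash} at scale $w$, with $T=ct\,\D(F)$ and with $\chi=1$ on $\mathcal N\cap\supp\zeta$ and supported within distance $w$ of this set. Keep the notation $F'$. The defect now has bounded eccentricity and norm, and it is comparable to $tI$ where $\zeta=1$. For some $m=m(n)$,
\begin{equation}\label{crude}
|\nabla^2F'|+|\nabla\D|/|\D|^{1/2}\le Ct^{-m}/w .
\end{equation}

\smallskip
{\it Step 4. Preparing the rounded folds.} Consider a rounded fold $|s|<w$, where $\zeta=1$ and away from $\supp\chi$. There $\nabla^2v=\kappa w^{-1}\xi^2E_1+O(t)$, where $E_1=\pm\alpha/|\alpha|$ and $\kappa=(1-t)|\alpha||V''(s/w)|$. Choose $\kappa_0$ so that $\kappa\in[\kappa_0,1/\kappa_0]$ on a fraction $1-b$ of the width of every fold.

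Tile this part by cubes of side $\lambda=K\sqrt t\,w$. On each of them, freeze $\kappa$ and the defect $tD_0$ at the center. Take the frame $\xi_\alpha$ given by Proposition \ref{finish} for $h=h_0/K$, and identify $\R^{n-2}$ with $E_1^\perp$. With $f^*$ from Lemma \ref{seed}, add to $F'=(v,z)$ the pair
$$
\tilde v=\sqrt t\,\lambda\,v^*(x/\lambda),\qquad\tilde z=t\lambda\,z^*(x/\lambda)-\nabla v^T\tilde v .
$$
This changes the defect by $t\D(f^*)+2\tilde v\cdot\nabla^2v$. The $E_1^\perp$-component of $\nabla^2v$ is $O(t)$, together with its gradient. So the new defect, divided by $t$, tends to $D^*$ in $C^1$ on the rescaled cube as $t\to0$.

Since the bounds on $f^*$ are uniform in the frame, we can first choose $K=K(b,\kappa_0)$ so large that
\begin{equation}\label{fine}
|\nabla^2v|+|\nabla\D|/|\D|^{1/2}\le C/w
\end{equation}
for the new map, with $C$ independent of $b$. On the inner cubes, of side $\ell=\ell_*\lambda$, up to relative errors that vanish as $t\to0$,
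$$
\nabla^2v=\frac\kappa w(\xi_1^2,h\xi_2^2,\dots,h\xi_{n-1}^2),\qquad\D=t\delta_*S=\sigma^{10}\Big(h\,\frac\kappa w\,\ell\Big)^2S .
$$

\smallskip
{\it Step 5. Return to the manifold.} Insert the resulting map into \eqref{rep}, and use $u_1$ outside the components. For small $t$, and then small $\rho_0$ and $1/A_*$, the inner cubes satisfy the hypotheses of Proposition \ref{finish}, up to an arbitrarily small distortion of coordinates. Apply it on all of them, and call the result $u'$. The bound \eqref{fine} and the bound $C\sqrt t$ for the normalized $\rho'$ persist there.

The eccentricity of $D'$ and the ratio $\rho'/\theta$ are bounded by constants that depend only on $n$, through $C_0$. This fixes $\Gamma$, and then $c_0$ so that $\rho'\le\rho/2$. The other bounds in \eqref{s1} hold by construction. They show that $u'$ is $C^1$ across $\partial U$.

\smallskip
{\it Step 6. The new weight.} Let $\mathcal N'$ be the $Cw$-neighborhood of $\mathcal N$. Let $W$ be the closed set where $f_w$ is not locally affine, and let $d$ be the distance to $W$. Outside $W$ and $\supp\chi$, where $\zeta=1$, we have $F'=tF+(1-t)f$. There the left side of \eqref{fine} is $O(\sqrt t)$. Hence \eqref{wt}, \eqref{crude}, and \eqref{fine} give
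$$
A'\lesssim A_0+\Phi A\ \text{ on }U',\qquad\Phi=\begin{cases}t^{-m}/w&\text{on }J\cup\mathcal N',\\ \min\{1/w,\ \sqrt t\,(1+1/d)\}&\text{elsewhere.}\end{cases}
$$
In each cube, outside $J\cup\mathcal N'$, the set $U'\cap W$ has measure $O(bw)$, and the set $\{0<d<s\}$ has measure $O(s)$. For $1<p\le2$, we obtain
$$
\int_{U'}(\Phi A)^p\lesssim\Big(w^{1-p}\big(b+\sqrt t\,\log\tfrac1w+t^{-2m}r_0\big)+\tau\,t^{-2m}w^{-2}\Big)\int_UA^p .
$$
Choose $b$ small, then $t$ small, then $p>1$ with $w^{1-p}\le2$, and then $\tau$ small. This gives the first inequality in \eqref{s2}.

Finally, $|J|\le|U|/2$, and every point outside $J$ lies within a bounded distance of a fold. So it lies within a bounded distance of a set of normalized measure at least $cw$ on which $D'=0$. This gives the second inequality.
\end{proof}

\subsection{Main theorem and examples}

\begin{theorem}\label{main}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge3$ satisfying Framework {\rm(G)}. Then there is $p>1$ such that every smooth immersion $u_0:M\to\R^{2n-1}$ with $du_0\cdot du_0<g$ is a uniform limit of isometric immersions of class $C^1\cap W^{2,p}$. Their second fundamental forms satisfy the Gauss equations a.e. If $u_0$ is an embedding, they can be chosen to be embeddings.
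\end{theorem}

\begin{proof}
By the Nash--Kuiper theorem \cite{Na,Ku}, $u_0$ is a uniform limit of $C^1$ immersions, or embeddings, that induce the metric $(1-\delta)g$, for any small $\delta>0$. Smoothing one of them in $C^1$ gives a smooth admissible map $u^0$, close to $u_0$, with $U=M$ and $\rho\le\min\{\rho_0,1/(8C_*)\}$. Choose $A_0\ge A_*$, and let $u^j$ be obtained by iterating Proposition \ref{stage}.

By \eqref{s2}, both $|U_j|$ and $\int_{U_j}A_j^p$ decay geometrically. The function $du^{j+1}-du^j$ is continuous and vanishes outside $U_j$. On $U_j$ it is $C^1$, with gradient $O(A_j)$. Hence it belongs to $W^{1,p}(M)$, and the norms of these differences are summable. By \eqref{s1}, the sequence converges in $C^1\cap W^{2,p}$ to a map $u$ with $D=0$. Proposition \ref{gauss} gives the Gauss equations.

Moreover, $|du-du^0|\le1/4$ and $|u-u^0|\le2C_*/A_0$. If $u^0$ is an embedding, the first bound makes $u$ injective on balls of a radius depending only on $u^0$. For large $A_0$, the second bound makes $u$ injective on $M$, and as close to $u^0$ as we wish.
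\end{proof}

\begin{theorem}
{\rm(i)} Let $n\ge3$. For $\mathbb H^n$ and for every closed hyperbolic $n$-manifold, the least $N$ for which there is an isometric immersion into $\R^N$ of class $W^{2,1}_{loc}$ is $2n-1$. It is attained in $C^1\cap W^{2,p}_{loc}$ for some $p>1$.

{\rm(ii)} Every closed Riemannian three-manifold with nowhere vanishing curvature tensor has an isometric embedding into $\R^5$ of class $C^1\cap W^{2,p}$ for some $p>1$. If its sectional curvature is negative, the dimension $5$ is optimal.
\end{theorem}

\begin{proof}
Every closed $n$-manifold immerses smoothly in $\R^{2n-1}$ \cite{Wh}, and every closed three-manifold embeds smoothly in $\R^5$ \cite{Wa}. A small multiple of such a map satisfies $du_0\cdot du_0<g$. Apply Theorem \ref{main} with Examples \ref{ex1} and \ref{ex2}. Closed hyperbolic manifolds exist in every dimension \cite{Bo}, so the immersion of $\mathbb H^n$ is obtained by lifting. The lower bounds follow from Proposition \ref{gauss}.
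\end{proof}

\begin{thebibliography}{99}
\bibitem{Bo} A. Borel, Compact Clifford--Klein forms of symmetric spaces, Topology 2 (1963).
\bibitem{Br} U. Brehm, Extensions of distance reducing mappings to piecewise congruent mappings on $\R^m$, J. Geom. 16 (1981).
\bibitem{BZ} Yu. D. Burago and V. A. Zalgaller, Isometric piecewise linear immersions of two-dimensional manifolds with polyhedral metrics into $\R^3$, St. Petersburg Math. J. 7 (1996).
\bibitem{CS} W. Cao and L. Sz\'ekelyhidi, Global Nash--Kuiper theorem for compact manifolds, J. Differential Geom. 122 (2022).
\bibitem{Car} \'E. Cartan, Sur les vari\'et\'es de courbure constante d'un espace euclidien ou non euclidien, Bull. Soc. Math. France 47 (1919), 48 (1920).
\bibitem{CSW} G.-Q. Chen, M. Slemrod, and D. Wang, Isometric immersions and compensated compactness, Comm. Math. Phys. 294 (2010); arXiv:0805.2433.
\bibitem{CK} S.-S. Chern and N. H. Kuiper, Some theorems on the isometric imbedding of compact Riemann manifolds in Euclidean space, Ann. of Math. 56 (1952).
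\bibitem{CM} S. Conti and F. Maggi, Confining thin elastic sheets and folding paper, Arch. Ration. Mech. Anal. 187 (2008).
\bibitem{DOV} M. Dajczer, C.-R. Onti, and Th. Vlachos, Isometric immersions with flat normal bundle between space forms, Arch. Math. 116 (2021).
\bibitem{EG} L. C. Evans and R. F. Gariepy, Measure Theory and Fine Properties of Functions, CRC Press, 1992.
\bibitem{FM} I. Fonseca and J. Mal\'y, From Jacobian to Hessian: distributional form and relaxation, Riv. Mat. Univ. Parma (2005).
\bibitem{GR} M. Gromov and V. A. Rokhlin, Embeddings and immersions in Riemannian geometry, Russian Math. Surveys 25 (1970).
\bibitem{HW} N. Hungerb\"uhler and M. Wasem, The one-sided isometric extension problem, Results Math. 71 (2017).
\bibitem{Ku} N. H. Kuiper, On $C^1$-isometric imbeddings I, II, Indag. Math. 17 (1955).
\bibitem{LP} M. Lewicka and M. R. Pakzad, Convex integration for the Monge--Amp\`ere equation in two dimensions, Anal. PDE 10 (2017).
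\bibitem{LM} Z. Liu and J. Mal\'y, A strictly convex Sobolev function with null Hessian minors, Calc. Var. Partial Differential Equations 55 (2016).
\bibitem{Mi} G. J. Minty, On the maximal domain of a ``monotone'' function, Michigan Math. J. 8 (1961).
\bibitem{Mo} J. D. Moore, Isometric immersions of space forms in space forms, Pacific J. Math. 40 (1972).
\bibitem{Na} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954).
\bibitem{NN} I. Newell and L. Nguyen, Cartan's and Gauss's equations and rigidity theorems for isometric embeddings in low Sobolev regularity, arXiv:2607.02412.
\bibitem{Ot} T. Otsuki, Isometric imbedding of Riemann manifolds in a Riemann manifold, J. Math. Soc. Japan 6 (1954).
\bibitem{Wa} C. T. C. Wall, All $3$-manifolds imbed in $5$-space, Bull. Amer. Math. Soc. 71 (1965).
\bibitem{Wh} H. Whitney, The singularities of a smooth $n$-manifold in $(2n-1)$-space, Ann. of Math. 45 (1944).
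\bibitem{H2n} A proper real analytic isometric embedding of $\mathbb H^2$ into $\R^4$ and smooth isometric immersions of $\mathbb H^n$ into $\R^{2n}$, arXiv:2612.45043.
\end{thebibliography}
\end{document}
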